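\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\DD}{D^2_{\mathcal X}}
\newcommand{\e}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\Large\bf Failure of the Aleksandrov--Bakelman--Pucci estimate at the homogeneous dimension in the Heisenberg groups}
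\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximum principles with $L^q$ data for operators built on the horizontal Hessian of the Heisenberg group $\He^n$. The main result is that the Aleksandrov--Bakelman--Pucci estimate, conjectured with $q$ equal to the homogeneous dimension $Q=2n+2$, is false for every $n$. It fails for all $q\le Q+4/5$, for linear operators with smooth coefficients and fixed ellipticity constants. In the same range the Dirichlet problem for an operator with measurable coefficients can have more than one solution with horizontal second derivatives in $L^q$. The corresponding estimate for the horizontal Monge--Amp\`ere operator fails for all $q<Q+1$. The proofs iterate a perturbation of uniformly convex functions that lowers the determinant of the Hessian in the mean.
\end{abstract}

\tableofcontents

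\section{Introduction}

Let $m=2n$ and denote by $\xi=(x,z)\in\R^m\times\R$ the points of the Heisenberg group $\He^n$. Its generators $\mX=\{X_1,\dots,X_m\}$ are
\[
X_i=\frac{\partial}{\partial x_i}+\frac12(Jx)_i\frac{\partial}{\partial z},
\qquad Jx:=(-x_2,x_1,\dots,-x_m,x_{m-1}),
\]
and we write $D_\mX u:=(X_1u,\dots,X_mu)$ and $(\DD u)_{ij}:=(X_iX_ju+X_jX_iu)/2$ for the horizontal gradient and Hessian. We consider the operators in non-divergence form
\begin{equation}\label{L}
Lu=\tr\big(a(\xi)\DD u\big),\qquad 0<\lambda I\le a(\xi)\le\Lambda I,
\end{equation}
in a bounded open set $\Omega$. The question is for which exponents $q$ the estimate
\begin{equation}\label{ABP}
\sup_\Omega u\le\sup_{\partial\Omega}u^++C\|Lu\|_{L^q(\Omega)}
\end{equation}
holds with $C$ depending only on $n,q,\Omega,\lambda,\Lambda$. Its counterpart for the Monge--Amp\`ere operator is
\begin{equation}\label{Alex}
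\sup_\Omega|u|\le C\big\|(\det\DD u)^{1/m}\big\|_{L^q(\Omega)}
\end{equation}
for functions $u$ that vanish on $\partial\Omega$ and are \emph{$\mX$-convex}, that is, $\DD u\ge0$.

In $\R^m$, with the usual Hessian, both inequalities hold with $q=m$. They are the classical estimates of Aleksandrov, Bakelman, and Pucci, see \cite[Chapter 9]{GT}. The Krylov--Safonov theory rests on them, and so do the comparison principles for $W^{2,m}$ solutions of linear equations and of the Monge--Amp\`ere equation \cite{RT}.

In $\He^n$ the role of the dimension is usually played by $Q:=m+2$, the exponent in the volume growth of balls. Danielli, Garofalo, and Nhieu \cite{DGN1} proved that \eqref{ABP} cannot hold for all ellipticity constants if $q<Q$, and that \eqref{Alex} is false for $q=m$. Since that paper, \eqref{ABP} with $q=Q$ has been the conjectured form of the maximum principle in Carnot groups, and it was one of the motivations for the theory of convex functions on these groups \cite{DGN2}. Estimates of Aleksandrov type with other right hand sides are known. Guti\'errez and Montanari \cite{GM} and Garofalo and Tournier \cite{GaT} add to the determinant terms containing $\partial_zu$, and Balogh, Calogero, and Krist\'aly \cite{BCK} use the measure of a horizontal normal mapping. The Harnack inequalities of \cite{GuT,AGT} avoid \eqref{ABP}, at the price of restrictions on the coefficients.

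In this paper we show that the conjecture is false in every Heisenberg group, and that it remains false for some exponents larger than $Q$. The solutions in \cite{DGN1} have one singular point, and such examples stop at $q=Q$. To go further we must solve three problems.

1. We need a mechanism with no Euclidean analogue. Our setting resembles that of the comparison principle of Bardi and Mannucci \cite{BM} for subelliptic Monge--Amp\`ere equations. They work among \emph{uniformly} $\mX$-convex functions, where $\log\det\DD u$ is a well-behaved operator, and add a small explicit perturbation that raises the determinant at every point. We stay in the same class, but look for perturbations that lower a power of the determinant in the mean. For $\phi\in C_c^\infty(\He^1)$ an integration by parts gives
\begin{equation}\label{second}
\int\big[\det(I+\e\DD\phi)^p-1\big]
=\frac{p\,\e^2}{2}\int\Big[(p-1)(\tr\DD\phi)^2-\frac32(\partial_z\phi)^2\Big]+o(\e^2).
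\end{equation}
The last term in the integral comes from the commutator $[X_1,X_2]=\partial_z$ and is the one found in \cite{GM}. For Gaussian wave packets the two squares have almost the same integral, so the right hand side is negative for $p<5/2$. The conjectured exponent corresponds to $p=Q/m=2$, which is below this threshold. By repeating the perturbation on smaller and smaller scales we make the integral of $(\det\DD u)^p$ as small as we wish.

\smallskip
2. Along the iteration the Hessians become more and more eccentric, and the associated linear operators lose their uniform ellipticity. We restore isotropy by perturbations that oscillate only in the variables $x$. As in \cite{BM}, these add to the horizontal Hessian a term of rank one. Their cost at a matrix $A$ is $\det A\cdot\lmax(A)^{q-m}$, so this is the quantity that must be lowered, and we adapt the shape of the wave packet to $A$ for that purpose.

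\smallskip
3. For $n\ge2$ the automorphisms of the group do not act transitively on positive definite matrices, as they do for $n=1$. We reduce the problem to $\He^1$ by starting from a Hessian that is very large in $m-2$ directions.

\medskip
The outcome is the following.

\begin{theorem}\label{main}
Let $n\ge1$ and $q=Q+4/5$. There is $\delta_0=\delta_0(n)>0$ with this property. For every nonempty bounded open set $\Omega\subset\He^n$ there are functions $v_k\in C^\infty(\He^n)$ and smooth symmetric matrices $a_k$, with $\delta_0I\le a_k\le(1+\delta_0)I$, such that
\[
v_k\le0\ \text{ on }\partial\Omega,\qquad\sup_\Omega v_k\ge1,\qquad
\big\|\tr(a_k\DD v_k)\big\|_{L^q(\Omega)}\to0 .
\]
In particular \eqref{ABP} is false for every $q\le Q+4/5$.
\end{theorem}

The same construction produces exact solutions. For $\delta\ge0$ set
\begin{equation}\label{F}
F_\delta(A):=\lmin(A)+\delta\tr A=\min_{|e|=1}\tr\big((e\otimes e+\delta I)A\big),
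\end{equation}
and let $W^{2,q}_\mX(\Omega)$ be the space of functions $u$ with $u,X_iu,X_iX_ju\in L^q(\Omega)$.

\begin{theorem}\label{flex}
Let $q=Q+4/5$ and $0\le\delta\le\delta_0$. Let $\Omega\subset\He^n$ be bounded and open, and let $u_0\in C^\infty(\He^n)$ satisfy $F_\delta(\DD u_0)>0$ in $\ol\Omega$. Then for every $\e>0$ there is $u\in C(\ol\Omega)\cap W^{2,q}_\mX(\Omega)$ such that
\[
F_\delta(\DD u)=0\ \text{ a.e. in }\Omega,\qquad u=u_0\ \text{ on }\partial\Omega,\qquad\sup_\Omega|u-u_0|\le\e .
\]
If $\delta=0$, then $u$ is $\mX$-convex.
\end{theorem}

As a consequence, for some operator \eqref{L} with measurable coefficients the homogeneous Dirichlet problem in a ball has a nonzero solution in $W^{2,Q+4/5}_\mX$ (Example \ref{exlin}). The examples of \cite{DGN1} are in $W^{2,q}_\mX$ with $q<Q$. For the Monge--Amp\`ere operator we reach a larger exponent.

\begin{theorem}\label{MA}
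Let $n\ge1$, $1\le q<Q+1$, and $\mathcal B=\{|x|^2+z^2<1\}\subset\He^n$. There are $u_k\in C^\infty(\He^n)$ with $\DD u_k>0$ in $\ol{\mathcal B}$ and $u_k=0$ on $\partial\mathcal B$, such that
\[
u_k(0)\to-1,\qquad\int_{\mathcal B}(\det\DD u_k)^{q/m}\to0 .
\]
In particular \eqref{Alex} is false for every $q<Q+1$.
\end{theorem}

We do not claim that the exponents $Q+4/5$ and $Q+1$ are optimal, see Remark \ref{limits}.

The iteration is a form of convex integration \cite{MS}, and we organize it by means of the quasiconvex envelopes of the Calculus of Variations \cite{Da}. In the Euclidean setting, rank-one oscillations were used by Astala, Faraco, and Sz\'ekelyhidi \cite{AFS} to build singular solutions of elliptic equations in the plane. Liu and Mal\'y \cite{LM} constructed strictly convex Sobolev functions with degenerate Hessian. The $L^2$ theory of the horizontal Hessian that underlies \eqref{second} was developed by Domokos and Manfredi \cite{DM} in connection with the Cordes condition.

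Section \ref{pert} contains the definitions and the rules for combining perturbations. In Section \ref{lower} we show that the determinant can be lowered, first in $\He^1$ and then in $\He^n$. Section \ref{DP} is about the Dirichlet problem and completes the proofs of the three theorems.

\section{Perturbations of the horizontal Hessian}\label{pert}

\subsection{Definitions}

We denote by $S^m$ the symmetric $m\times m$ matrices, by $S^m_+$ the positive definite ones, and by $|A|$ the Euclidean norm. The mean value of $g$ on a set $V$ is $\av{g}_V$. The group law and the dilations are
\[
(x,z)\circ(x',z')=\big(x+x',\,z+z'+\tfrac12Jx\cdot x'\big),\qquad d_r(x,z)=(rx,r^2z).
\]
The fields $X_i$ are left invariant, homogeneous of degree one, and divergence free. On functions of $x$ alone, $\DD$ is the usual Hessian. In particular $\DD(\frac12Ax\cdot x)=A$.

\begin{definition}
A \emph{cell} is a nonempty bounded open set $V\subset\He^n$ with $|\partial V|=0$. A \emph{perturbation} is a pair $(V,\phi)$ where $V$ is a cell and $\phi\in C_c^\infty(V)$. Given an open set $\mO\subset S^m$ and $A\in\mO$, the perturbation is \emph{admissible at $A$} if $A+\DD\phi(\xi)\in\mO$ for all $\xi$.
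\end{definition}

We use two symmetries. First, a \emph{copy} of $(V,\phi)$ of size $r$ is a pair $(V',\phi')$ with
\[
V'=\xi_0\circ d_rV,\qquad\phi'(\xi_0\circ d_r\xi)=r^2\phi(\xi).
\]
The matrix $\DD\phi'$ has on $V'$ the same distribution as $\DD\phi$ on $V$, whereas $\phi'=O(r^2)$ and $D_\mX\phi'=O(r)$.

Second, if $T$ is invertible and $T^TJT=cJ$ for some $c\in\R$, then $\Theta(x,z)=(Tx,cz)$ is an automorphism with constant Jacobian, and
\begin{equation}\label{auto}
\DD\big(\phi(\Theta\,\cdot)\big)(\xi)=T^T\,\DD\phi(\Theta\xi)\,T .
\end{equation}
If $n=1$ every invertible $T$ is allowed, with $c=\det T$. For any $n$ we may take $T=\diag(T',I_{m-2})$ with $\det T'=1$.

\begin{definition}
The \emph{envelope} of a continuous function $U:\mO\to[0,+\infty)$ is
\[
\wt U(A):=\inf\Big\{\av{U(A+\DD\phi)}_V:\ (V,\phi)\text{ admissible at }A\Big\},\qquad A\in\mO .
\]
\end{definition}

\subsection{Basic properties of the envelope}

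\begin{proposition}\label{env}
The function $\wt U$ is upper semicontinuous and $0\le\wt U\le U$. Moreover:
\begin{itemize}
\item[(i)] $\wt U(A)\le\big\langle\wt U(A+\DD\phi)\big\rangle_V$ whenever $(V,\phi)$ is admissible at $A$;
\item[(ii)] $t\mapsto\wt U(A+t\,e\otimes e)$ is convex on every interval where it is defined, for all $A\in S^m$ and $e\in\R^m$;
\item[(iii)] if $\wt U\le\theta U$ in $\mO$ for some $\theta<1$, then $\wt U\equiv0$.
\end{itemize}
\end{proposition}

These facts are well known in the Euclidean case. The proof needs two lemmata, which will be used again in Section \ref{DP}.

\begin{lemma}\label{insert}
Let $H(A,N)\ge0$ be continuous on $\{(A,N):A\in\mO,\ A+N\in\mO\}$ and set
\[
h(A):=\inf\Big\{\av{H(A,\DD\phi)}_V:\ (V,\phi)\text{ admissible at }A\Big\}.
\]
Then $h$ is upper semicontinuous. Let $\Omega$ be bounded and open, and let $u\in C^\infty(\He^n)$ satisfy $\DD u(\ol\Omega)\subset\mO$. For every $\e>0$ there is $\psi\in C_c^\infty(\Omega)$ such that $|\psi|+|D_\mX\psi|\le\e$, $\DD(u+\psi)(\ol\Omega)\subset\mO$, and
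\[
\int_\Omega H(\DD u,\DD\psi)\le\int_\Omega h(\DD u)+\e .
\]
\end{lemma}

\begin{proof}
A perturbation admissible at $A$ is admissible at the nearby matrices, and the mean value depends continuously on $A$. Hence $h$ is upper semicontinuous.

Fix $\eta>0$ and let $\mathcal K:=\DD u(\ol\Omega)$. On this compact set $h$ is a decreasing limit of continuous functions. So there is a continuous $h_1\ge h$ on $\mathcal K$ with $\int_\Omega h_1(\DD u)\le\int_\Omega h(\DD u)+\eta$. For each $A\in\mathcal K$ choose $(V_A,\phi_A)$ admissible at $A$ with $\av{H(A,\DD\phi_A)}_{V_A}\le h_1(A)+\eta$. Choose also an open neighborhood $\mathcal N_A$ of $A$ in $\mathcal K$ such that, for all $A'\in\mathcal N_A$, this perturbation is admissible at $A'$ and
\[
H(A',\DD\phi_A)\le H(A,\DD\phi_A)+\eta\ \text{ everywhere},\qquad h_1(A)\le h_1(A')+\eta .
\]
The open sets $\Omega_A:=\{\xi\in\Omega:\DD u(\xi)\in\mathcal N_A\}$ cover $\Omega$. For a copy $(V',\phi')$ of $(V_A,\phi_A)$ with $V'\subset\Omega_A$ we get
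\begin{equation}\label{onecopy}
\int_{V'}H(\DD u,\DD\phi')\le\int_{V'}\big(h_1(\DD u)+3\eta\big).
\end{equation}

The Vitali covering theorem holds for the balls of a homogeneous distance, because the Lebesgue measure is doubling. It implies that a bounded open set can be filled, up to arbitrarily small measure, by finitely many disjoint copies of a given cell, of arbitrarily small size. Indeed, we cover half of the set with finitely many disjoint small balls, place in each ball a copy that takes a fixed fraction of it, remove the closures of these copies, and repeat.

Now fill $\Omega$, up to measure $\eta$, with finitely many disjoint balls, each contained in some $\Omega_A$. Fill each ball with small copies of the corresponding $V_A$, so that the part of $\Omega$ left uncovered has measure at most $2\eta$. Let $\psi$ be the sum of the copies of the functions $\phi_A$. If the sizes are small enough, $|\psi|+|D_\mX\psi|\le\e$. On the uncovered part $H(\DD u,\DD\psi)\le\max_{\mathcal K}H(\cdot,0)$. We add the inequalities \eqref{onecopy} and take $\eta$ small.
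\end{proof}

\begin{lemma}\label{rankone}
Let $e\in\R^m\setminus\{0\}$, $t_-<0<t_+$, and let $\mu\in(0,1)$ satisfy $\mu t_++(1-\mu)t_-=0$. Let $H:\mathcal N\to[0,+\infty)$ be upper semicontinuous on a neighborhood $\mathcal N\subset S^m$ of the segment $\{t\,e\otimes e:t_-\le t\le t_+\}$. For every $\e>0$ there is a perturbation such that $\DD\phi$ takes values in $\mathcal N$ and
\[
\av{H(\DD\phi)}_V\le\mu H(t_+e\otimes e)+(1-\mu)H(t_-e\otimes e)+\e .
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$. By mollifying a step function with mean zero and integrating twice, we find a smooth $1$-periodic $g$ with $t_-\le g''\le t_+$, such that $g''=t_+$ on a fraction at least $\mu-\eta$ of the period and $g''=t_-$ on a fraction at least $1-\mu-\eta$. Let $V$ be the unit cube and $\chi\in C_c^\infty(V)$, with $0\le\chi\le1$ and $\chi=1$ outside a subset of $V$ of measure $\eta$. For $\phi_k:=k^{-2}\chi(\xi)\,g(k\,e\cdot x)$ we have
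\[
\DD\phi_k=\chi\,g''(k\,e\cdot x)\,e\otimes e+O(1/k).
\]
For large $k$ this matrix is everywhere $O(1/k)$-close to the segment. It is $O(1/k)$-close to $t_+e\otimes e$ and to $t_-e\otimes e$ on sets of measure at least $\mu-3\eta$ and $1-\mu-3\eta$, respectively. Since $H$ is upper semicontinuous, and therefore bounded near the segment, the conclusion follows for $\eta$ small and $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{env}]
We apply Lemma \ref{insert} with $H(A,N)=U(A+N)$, so that $h=\wt U$. This gives the semicontinuity, and the choice $\phi=0$ gives $\wt U\le U$. Taking $\Omega=V$ and $u=\frac12Ax\cdot x+\phi$, we obtain a perturbation $(V,\phi+\psi)$ admissible at $A$ with
\[
\av{U(A+\DD\phi+\DD\psi)}_V\le\big\langle\wt U(A+\DD\phi)\big\rangle_V+\e/|V| ,
\]
which proves (i). Statement (ii) follows from (i) and Lemma \ref{rankone} with $H(N)=\wt U(A+N)$. Under the assumption of (iii), the inequality (i) gives $\wt U(A)\le\theta\av{U(A+\DD\phi)}_V$ for all admissible perturbations. Thus $\wt U(A)\le\theta\wt U(A)$.
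\end{proof}

\subsection{Return to a fixed matrix}

For $\delta\ge0$ the function $F_\delta$ in \eqref{F} is concave, nondecreasing, and Lipschitz. So $\mO_\delta:=\{F_\delta>0\}$ is an open convex cone that contains $\mO_0=S^m_+$. We denote by $\mathcal U(\delta,q)$ the class of continuous functions $U:\ol\mO_\delta\to[0,+\infty)$ that vanish on $\partial\mO_\delta$ and are positively homogeneous of degree $q$. Their envelopes, taken in $\mO_\delta$, are homogeneous of the same degree. For $\gamma\ge0$ and $S\in S^m_+$ we set
\[
W_\gamma(S):=\lmax(S)^{q-m}\det\big(S+\gamma\lmax(S)I\big).
\]

\begin{lemma}\label{return}
Let $U\in\mathcal U(\delta,q)$, $A_0\in S^m_+$, and $C_0:=\tr A_0/\lmin(A_0)$. Then
\begin{equation}\label{ret}
\wt U\big(A_0^{1/2}SA_0^{1/2}\big)\le W_{C_0\delta}(S)\,\wt U(A_0)\qquad\forall\,S\in S^m_+ .
\end{equation}
Moreover, if $\wt U(A_0)=0$ then $\wt U\equiv0$ in $\mO_\delta$.
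\end{lemma}

\begin{proof}
Consider a line $A(t)=A+t\,v\otimes v$, $v\ne0$, that meets $\mO_\delta$. Then $A(t)\in\mO_\delta$ exactly for $t$ in a half-line $(-t_*,+\infty)$. There $\wt U(A(t))$ is convex, and it tends to $0$ as $t\to-t_*$ because $0\le\wt U\le U$. Hence
\begin{equation}\label{chord}
\wt U(A(t))\le\frac{t+t_*}{t'+t_*}\,\wt U(A(t')),\qquad-t_*<t\le t'.
\end{equation}
In particular $\wt U$ is nondecreasing on $\mO_\delta$. Every matrix is below a multiple of $A_0$, so the last statement follows.

Let $S=\sum_j\mu_je_j\otimes e_j$ with $e_j$ orthonormal, and set $c:=\lmax(S)$, $v_j:=A_0^{1/2}e_j$. Then
\[
A_0^{1/2}SA_0^{1/2}=\sum_j\mu_jv_j\otimes v_j,\qquad A_0=\sum_jv_j\otimes v_j .
\]
We raise the coefficients from $\mu_j$ to $c$, one at a time. At step $i$ we move on the line $A(t)=\sum_{j\ne i}\mu_j'v_j\otimes v_j+t\,v_i\otimes v_i$, where $0<\mu_j'\le c$. This matrix is positive definite for $t>0$. For $t\le0$, testing it on the vector $A_0^{-1/2}e_i$ gives $\lmin(A(t))\le t\,\lmin(A_0)$, while $\tr A(t)\le c\tr A_0$. Therefore $0\le t_*\le C_0\delta c$, and by \eqref{chord} the step costs at most a factor $\mu_i/c+C_0\delta$. After $m$ steps we reach $cA_0$, where $\wt U(cA_0)=c^q\,\wt U(A_0)$. The product of all these factors is $W_{C_0\delta}(S)$.
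\end{proof}

\section{Lowering the determinant in the mean}\label{lower}

\subsection{The first Heisenberg group}

In this subsection $n=1$ and $\mO=S^2_+$.

\begin{theorem}\label{H1}
The envelope $\wt U$ vanishes identically in each of the following cases:
\begin{itemize}
\item[(i)] $U(A)=\det A\cdot(\tr A^s)^{\kappa/s}$, where $\kappa=14/5$ and $s\in(0,1)$ is small enough;
\item[(ii)] $U(A)=(\det A)^p$, where $1\le p<5/2$.
\end{itemize}
\end{theorem}

The function in (i) is a smooth majorant of $\det A\cdot\lmax(A)^\kappa$. In both cases the second variation is controlled by the quadratic forms
\[
P_{\alpha,\beta}(M):=(\beta M_{11}+\alpha M_{22})^2-\beta M_{11}^2-\alpha M_{22}^2-2\alpha M_{12}^2,\qquad M\in S^2 .
\]
We need three lemmata. The first is the only place where the non-commutativity of the fields is exploited.

\begin{lemma}\label{gauss}
For every $t>0$ there is a sequence $\phi_k\in C_c^\infty(\He^1)$ such that $M=\DD\phi_k$ satisfies
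\[
\int M_{11}^2\to\frac34t^2,\qquad\int M_{22}^2\to\frac34t^{-2},\qquad\int M_{11}M_{22}\to-\frac14,\qquad\int M_{12}^2\to\frac12 .
\]
\end{lemma}

\begin{proof}
By \eqref{auto} with $T=\diag(t^{1/2},t^{-1/2})$ it is enough to treat $t=1$. Let $\zeta:=x_1+ix_2$ and $\psi:=\exp(iz-|x|^2/4)$. From $X_1=\partial_{x_1}-\frac{x_2}2\partial_z$ and $X_2=\partial_{x_2}+\frac{x_1}2\partial_z$ we get $X_1\psi=-\frac\zeta2\psi$ and $X_2\psi=\frac{i\zeta}2\psi$. Hence
\[
\DD\psi=\psi\,N(x),\qquad N=-\frac12I+\frac{\zeta^2}4\begin{pmatrix}1&-i\\-i&-1\end{pmatrix}.
\]
Writing $\zeta^2/4=b_1+ib_2$, we have
\[
\re N=\begin{pmatrix}b_1-\frac12&b_2\\b_2&-b_1-\frac12\end{pmatrix},\qquad
\im N=\begin{pmatrix}b_2&-b_1\\-b_1&-b_2\end{pmatrix}.
\]

Take $\chi\in C_c^\infty(\He^1)$ with $\int_\R\chi(0,z)^2dz=1/\pi$, and set
\[
\chi_k(\xi):=\chi(d_{1/k}\xi),\qquad\phi_k:=k^{-1}\chi_k\re\psi .
\]
The first and second horizontal derivatives of $\chi_k$ are $O(1/k)$ and are supported in $\{|z|\le Ck^2\}$. Because of the Gaussian decay in $x$,
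\[
\big\|\DD\phi_k-k^{-1}\chi_k\re(\psi N)\big\|_{L^2}=O(1/k).
\]
For any quadratic form $P$, the function $P(\re(e^{iz}N))$ equals $\frac12[P(\re N)+P(\im N)]$ plus multiples of $\cos2z$ and $\sin2z$. We change $z$ into $k^2z$ and use the Riemann--Lebesgue lemma and dominated convergence to obtain
\[
\int P(\DD\phi_k)\to\frac1{2\pi}\int_{\R^2}\big[P(\re N)+P(\im N)\big]e^{-|x|^2/2}\,dx .
\]
For the standard Gaussian measure, $b_1$ and $b_2$ have mean $0$ and $|\zeta|^4$ has mean $8$. So $b_1^2$ and $b_2^2$ have mean $1/4$. The four limits are therefore $\frac14+\frac14+\frac14$ (twice), $\frac14-\frac14-\frac14$, and $\frac14+\frac14$.
\end{proof}

\begin{lemma}\label{neg}
Let $1\le\alpha\le\beta$, and assume that either $\alpha+\beta=24/5$ or $\alpha=\beta<5/2$. Then there is $\phi\in C_c^\infty(\He^1)$ with $\int P_{\alpha,\beta}(\DD\phi)<0$.
\end{lemma}

\begin{proof}
Along the sequence of Lemma \ref{gauss} the integral tends to
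\[
\frac34\Big(\beta(\beta-1)t^2+\alpha(\alpha-1)t^{-2}\Big)-\frac12\alpha\beta-\alpha .
\]
The infimum over $t>0$ is $\frac32\sqrt{\alpha(\alpha-1)\beta(\beta-1)}-\frac12\alpha(\beta+2)$. It is negative if and only if
\begin{equation}\label{cond}
\alpha(\beta+2)^2-9(\alpha-1)\beta(\beta-1)>0 .
\end{equation}
For $\alpha=\beta$ this means $3(\alpha-1)<\alpha+2$, that is, $\alpha<5/2$. For $\alpha+\beta=24/5$ we write $\alpha=2+y$ and $\beta=14/5-y$, with $-1\le y\le2/5$. The left hand side of \eqref{cond} becomes
\[
\frac{18-3y}{25}+y^2\Big(\frac{124}5-8y\Big),
\]
which is positive.
\end{proof}

For $0\le r\le1$, $0<s<1$, and $I+M>0$ we define
\[
A_r:=\diag(1,r),\qquad
f_r(M):=\det(I+M)\left(\frac{\tr\big[\big(A_r^{1/2}(I+M)A_r^{1/2}\big)^s\big]}{1+r^s}\right)^{\kappa/s}.
\]
This function is jointly continuous in $(r,M)$. For each $r$ it is smooth in $M$, and $f_r(0)=1$. Note that $f_0(M)=\det(I+M)(1+M_{11})^\kappa$.

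\begin{lemma}\label{hess}
Set $\theta_1:=1/(1+r^s)$, $\theta_2:=r^s/(1+r^s)$, $\beta:=1+\kappa\theta_1$, and $\alpha:=1+\kappa\theta_2$. Then
\[
\frac{d^2}{d\tau^2}f_r(\tau M)\Big|_{\tau=0}\le P_{\alpha,\beta}(M)+\kappa s|M|^2\qquad\forall\,M\in S^2 .
\]
\end{lemma}

\begin{proof}
For $r=0$ the explicit formula for $f_0$ shows that the left hand side equals $P_{1,1+\kappa}(M)$. Let $r>0$ and
\[
G(\tau):=\tr\big[(A_r+\tau A_r^{1/2}MA_r^{1/2})^s\big].
\]
The formula for the derivative of a matrix function at a diagonal matrix in terms of divided differences \cite[Theorem V.3.3]{Bh} gives, at $\tau=0$,
\[
\frac{G'}{sG}=\theta_1M_{11}+\theta_2M_{22},\qquad
\frac{G''}{sG}=-(1-s)\big(\theta_1M_{11}^2+\theta_2M_{22}^2\big)-2\theta_2\,\frac{1-r^{1-s}}{1-r}\,M_{12}^2 .
\]
The last quotient is understood as $1-s$ for $r=1$, and it is always at least $1-s$ by the concavity of $r^{1-s}$. The first two derivatives of $\log\det(I+\tau M)$ at $0$ are $\tr M$ and $-|M|^2$. Thus $g(\tau):=\log f_r(\tau M)$ satisfies $g'(0)=\beta M_{11}+\alpha M_{22}$ and
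\begin{align*}
g''(0)&\le-|M|^2-\kappa(1-s)\big(\theta_1M_{11}^2+\theta_2M_{22}^2+2\theta_2M_{12}^2\big)\\
&\le-\beta M_{11}^2-\alpha M_{22}^2-2\alpha M_{12}^2+\kappa s|M|^2 .
\end{align*}
The quantity to be estimated is $g'(0)^2+g''(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{H1}]
(i) The pairs $(\alpha,\beta)$ with $1\le\alpha\le\beta$ and $\alpha+\beta=2+\kappa=24/5$ form a compact set. By Lemma \ref{neg} and continuity there is $c_0>0$ such that each pair admits a nonzero $\phi\in C_c^\infty(\He^1)$ with
\[
\int P_{\alpha,\beta}(\DD\phi)\le-c_0\int|\DD\phi|^2 .
\]
Fix $s\in(0,1)$ with $\kappa s<c_0$.

Given $r\in[0,1]$, take $\alpha,\beta$ as in Lemma \ref{hess}, the corresponding $\phi$, and a cell $V$ that contains its support. Since $\int\DD\phi=0$, the Taylor expansion in $\tau$ of $\av{f_r(\tau\DD\phi)}_V$ has no linear term. Its quadratic term is negative by Lemma \ref{hess}. For small $\tau$ we thus have a perturbation admissible at $I$ with $\av{f_r(\tau\DD\phi)}_V<1$. This inequality persists for nearby values of $r$. By the compactness of $[0,1]$ there is $\theta<1$ such that every $r\in[0,1]$ has a perturbation $(V,\phi)$, admissible at $I$, with
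\[
\av{f_r(\DD\phi)}_V\le\theta .
\]

Any $A\in S^2_+$ can be written as $T^TT$, where $T=\sqrt c\,A_r^{1/2}R$ with $c>0$, $r\in(0,1]$, and $R$ orthogonal. Since $U$ is homogeneous and orthogonally invariant,
\[
U\big(T^T(I+M)T\big)=U(A)f_r(M).
\]
By \eqref{auto} the perturbation $(\Theta^{-1}V,\phi(\Theta\,\cdot))$ is admissible at $A$ and yields $\wt U(A)\le\theta U(A)$. We conclude by Proposition \ref{env}(iii).

(ii) The argument is the same, with the single function $f(M)=\det(I+M)^p$ in place of the family $f_r$. Its second variation at $0$ is $p^2(\tr M)^2-p|M|^2=P_{p,p}(M)$, and Lemma \ref{neg} applies.
\end{proof}

\subsection{Heisenberg groups of any dimension and uniformly elliptic cones}

\begin{theorem}\label{Hn}
Let $n\ge1$.
\begin{itemize}
\item[(i)] Let $q=Q+4/5$. There is $\delta_0>0$ such that $\wt U\equiv0$ for all $\delta\in[0,\delta_0]$ and all $U\in\mathcal U(\delta,q)$.
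\item[(ii)] Let $m<q<Q+1$ and $U(A)=(\det A)^{q/m}$ on $S^m_+$. Then $\wt U\equiv0$.
\end{itemize}
\end{theorem}

\begin{proof}
Set $\kappa:=q-m$. Then $\kappa=14/5$ in case (i), and $1<1+\kappa/2<5/2$ in case (ii). For $S'\in S^2_+$ let $\ell(S'):=\lmax(S')$ in case (i), $\ell(S'):=(\det S')^{1/2}$ in case (ii), and
\[
w(S'):=\det S'\cdot\max\{\ell(S'),1\}^\kappa\le\det S'+\det S'\cdot\ell(S')^\kappa .
\]
By Theorem \ref{H1}, for each $\eta>0$ there is a perturbation $(V,\phi)$ in $\He^1$ such that $S'=I+\DD\phi$ is positive definite and $\av{\det S'\cdot\ell(S')^\kappa}_V\le\eta$. Since $\ell\ge\det^{1/2}$, Jensen's inequality gives $\av{\det S'}_V\le\eta^{2/(2+\kappa)}$. We fix $\eta$ so small that
\[
\av{w(I+\DD\phi)}_V<1/2 .
\]

Next we transplant $\phi$ to $\He^n$. For $n=1$ the variables $x''$ and the second blocks below are absent, and $\chi=1$. Write $x=(x',x'')\in\R^2\times\R^{m-2}$ and
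\[
\Phi(x,z):=\chi(x'')\,\phi(x',z),\qquad V_1:=\{(x,z):(x',z)\in V,\ x''\in(0,1)^{m-2}\}.
\]
Here $\chi\in C_c^\infty((0,1)^{m-2})$, $0\le\chi\le1$, and $\chi=1$ on so large a part of the cube that
\begin{equation}\label{wless}
\av{w(I_2+\chi\DD\phi)}_{V_1}<1 .
\end{equation}
The fields $X_1,X_2$ involve only the variables $(x',z)$. So the upper left $2\times2$ block of $\DD\Phi$ is $\chi\DD\phi$, and the other entries are bounded. For $K>1$ let
\[
A_0:=\diag(I_2,K^2I_{m-2}),\qquad S_K:=I+A_0^{-1/2}\,\DD\Phi\,A_0^{-1/2},
\]
so that $A_0+\DD\Phi=A_0^{1/2}S_KA_0^{1/2}$. As $K\to\infty$,
\[
S_K\to S_\infty:=\diag(I_2+\chi\DD\phi,\,I_{m-2})\quad\text{uniformly}.
\]
The values of $S_\infty$ lie in a compact subset of $S^m_+$. Hence, for large $K$, $(V_1,\Phi)$ is admissible at $A_0$ in $S^m_+$, and a fortiori in every $\mO_\delta$.

(i) We have $W_0(S_\infty)\le w(I_2+\chi\DD\phi)$. By \eqref{wless} we can fix $K$ such that $\av{W_0(S_K)}_{V_1}<1$. This fixes $A_0$ and the constant $C_0$ of Lemma \ref{return}. Then we choose $\delta_0>0$ such that $\av{W_{C_0\delta_0}(S_K)}_{V_1}<1$. For $\delta\le\delta_0$ and $U\in\mathcal U(\delta,q)$, Proposition \ref{env}(i) and \eqref{ret} give
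\[
\wt U(A_0)\le\big\langle\wt U(A_0+\DD\Phi)\big\rangle_{V_1}\le\av{W_{C_0\delta_0}(S_K)}_{V_1}\wt U(A_0).
\]
Thus $\wt U(A_0)=0$, and $\wt U\equiv0$ by Lemma \ref{return}.

(ii) Now $U\in\mathcal U(0,q)$. Let $T=\diag(T',I_{m-2})$ with $\det T'=1$. The function $U$ is invariant under $A\mapsto T^TAT$, and so is $\wt U$ by \eqref{auto}. Since $T$ commutes with $A_0^{1/2}$, the inequality \eqref{ret} improves to
\[
\wt U\big(A_0^{1/2}SA_0^{1/2}\big)\le W_*(S)\,\wt U(A_0),\qquad W_*(S):=\inf_TW_0(T^TST).
\]
The function $W_*$ is upper semicontinuous and $W_*\le W_0$. For $S'=I_2+\chi\DD\phi$, the choice $T'=(\det S')^{1/4}(S')^{-1/2}$ shows that $W_*(S_\infty)\le w(S')$. By Fatou's lemma and \eqref{wless}, $\av{W_*(S_K)}_{V_1}<1$ for large $K$. We conclude as in case (i).
\end{proof}

\section{Non-uniqueness for the Dirichlet problem}\label{DP}

\subsection{Construction of strong solutions}

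In this subsection $q=Q+4/5$ and $0\le\delta\le\delta_0$, with $\delta_0$ from Theorem \ref{Hn}. Since $F_\delta(A)\le(1/m+\delta)\tr A$, the trace is positive on $\mO_\delta$. The function
\[
U(A):=F_\delta(A)^{1/2}(\tr A)^{q-1/2}
\]
belongs to $\mathcal U(\delta,q)$ and satisfies
\begin{equation}\label{FU}
F_\delta(A)^q\le C\,U(A)\quad\text{in }\mO_\delta .
\end{equation}
To obtain convergence of the second derivatives we must control the size of the perturbations as well.

\begin{lemma}\label{step}
There is $c_1>0$ such that every $A\in\mO_\delta$ has an admissible perturbation with
\[
\av{U(A+\DD\phi)+c_1|\DD\phi|^q}_V\le0.99\,U(A).
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\tr A=1$. Write $F:=F_\delta(A)$, so that $U(A)=F^{1/2}$. Fix $\sigma\in(0,1)$ with $0.97(1+\sigma)^q\le0.98$.

Suppose first that $F\le\sigma$. Let $e$ be a unit eigenvector for $\lmin(A)$ and $t:=F/(2+2\delta)$. For $|\tau|\le t$ we have $F_\delta(A+\tau e\otimes e)\ge F/2>0$. Using $e$ in the minimum in \eqref{F}, we also have $F_\delta(A\pm t\,e\otimes e)\le(1\pm\frac12)F$. Therefore
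\[
\frac{U(A+t\,e\otimes e)+U(A-t\,e\otimes e)}2\le\frac{\sqrt{3/2}+\sqrt{1/2}}2\,(1+\sigma)^q\,U(A)\le0.98\,U(A).
\]
Moreover $t^q\le F^{1/2}=U(A)$. If $c_1\le0.005$, the claim follows from Lemma \ref{rankone} with $t_\pm=\pm t$ and $H(N)=U(A+N)+c_1|N|^q$.

The remaining matrices form the compact set $\{\tr A=1,\ F_\delta(A)\ge\sigma\}$. By Theorem \ref{Hn}(i) each of them has an admissible perturbation with $\av{U(A+\DD\phi)}_V<U(A)/2$, and by compactness finitely many perturbations suffice. Since $U\ge\sqrt\sigma$ on this set, the claim holds there too if $c_1$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
We apply Lemma \ref{insert} repeatedly, with $\mO=\mO_\delta$ and $H(A,N)=U(A+N)+c_1|N|^q$. By Lemma \ref{step}, $h\le0.99\,U$. We obtain functions $u_{k+1}=u_k+\psi_k$ with $\psi_k\in C_c^\infty(\Omega)$, such that
\[
\DD u_k(\ol\Omega)\subset\mO_\delta,\qquad|\psi_k|+|D_\mX\psi_k|\le2^{-k-1}\e ,
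\]
and such that the positive numbers $E_k:=\int_\Omega U(\DD u_k)$ satisfy
\[
E_{k+1}+c_1\int_\Omega|\DD\psi_k|^q\le0.995\,E_k .
\]
Hence $E_k$ and $\|\DD\psi_k\|_{L^q}$ decay geometrically. By \eqref{FU},
\begin{equation}\label{Fto0}
\big\|F_\delta(\DD u_k)\big\|_{L^q(\Omega)}\to0 .
\end{equation}

Folland's estimate \cite{Fo} states that
\[
\|X_iX_j\psi\|_{L^q}\le C\Big\|\sum_lX_l^2\psi\Big\|_{L^q}\qquad\forall\,\psi\in C_c^\infty(\He^n),\quad1<q<\infty .
\]
So the series $\sum_k\psi_k$ converges in $W^{2,q}_\mX(\Omega)$, as well as uniformly. The limit $u$ of the sequence $u_k$ equals $u_0$ on $\partial\Omega$, and $|u-u_0|\le\e$. Since $F_\delta$ is Lipschitz, \eqref{Fto0} gives $F_\delta(\DD u)=0$ a.e. If $\delta=0$, $u$ is a uniform limit of smooth $\mX$-convex functions, and so it is $\mX$-convex.
\end{proof}

\subsection{Failure of the a priori estimates}

We use the functions
\begin{equation}\label{u0}
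u_0(x,z):=|x|^2+z^2-\rho^2,\qquad\DD u_0=2I+\tfrac12Jx\otimes Jx>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
After a left translation we may assume that $\Omega$ contains the ball $\{|x|^2+z^2<\rho^2\}$ for some $\rho>0$. Then $u_0\ge0$ on $\partial\Omega$. Let $u_k$ be the smooth functions constructed in the proof of Theorem \ref{flex}, with $\delta=\delta_0$ and $\e=\rho^2/2$. The functions $v_k:=-2u_k/\rho^2$ satisfy $v_k\le0$ on $\partial\Omega$ and $v_k(0)\ge1$.

Choose, in a measurable way, a unit eigenvector $e_k(\xi)$ for the least eigenvalue of $\DD u_k(\xi)$, and set $\hat a_k:=e_k\otimes e_k+\delta_0I$. Then
\[
\delta_0I\le\hat a_k\le(1+\delta_0)I,\qquad\tr(\hat a_k\DD u_k)=F_{\delta_0}(\DD u_k),
\]
and the last function tends to $0$ in $L^q(\Omega)$ by \eqref{Fto0}. Mollification preserves the bounds on $\hat a_k$. Since $\DD u_k$ is bounded in $\Omega$, a fine enough mollification $a_k$ satisfies $\|\tr((a_k-\hat a_k)\DD u_k)\|_{L^q(\Omega)}\le1/k$. The statement for smaller exponents follows from H\"older's inequality.
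\end{proof}

\begin{proof}[Proof of Theorem \ref{MA}]
By H\"older's inequality we may assume $q>m$. Take $u_0$ as in \eqref{u0} with $\rho=1$. We apply Lemma \ref{insert} with $\Omega=\mathcal B$, $\mO=S^m_+$, $H(A,N)=\det(A+N)^{q/m}$, and $\e=1/k$. By Theorem \ref{Hn}(ii), $h\equiv0$. So the functions $u_k=u_0+\psi$ given by the lemma have the required properties.
\end{proof}

\subsection{Examples and remarks}

\begin{example}\label{exlin}
Let $u$ be given by Theorem \ref{flex} with $\Omega=\mathcal B$, $u_0=|x|^2+z^2-1$, $\delta=\delta_0$, and $\e=1/2$. Let $a:=e\otimes e+\delta_0I$, where $e$ is a measurable unit eigenvector for the least eigenvalue of $\DD u$. Then $u\in C(\ol{\mathcal B})\cap W^{2,Q+4/5}_\mX(\mathcal B)$ solves
\[
\tr(a\DD u)=0\ \text{ a.e. in }\mathcal B,\qquad u=0\ \text{ on }\partial\mathcal B,
\]
and $u(0)\le-1/2$. Thus, for this single operator, \eqref{ABP} fails in the class of strong solutions whatever the constant $C$, even one that depends on $a$.
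\end{example}

\begin{example}\label{exMA}
The same choice with $\delta=0$ gives an $\mX$-convex function $u\in C(\ol{\mathcal B})\cap W^{2,Q+4/5}_\mX(\mathcal B)$ with
\[
\det\DD u=0\ \text{ a.e. in }\mathcal B,\qquad u=0\ \text{ on }\partial\mathcal B,\qquad u(0)<0 .
\]
By the comparison principle of \cite{BM}, the only $\mX$-convex viscosity solution of this problem is $0$. Hence $u$ is not a viscosity supersolution. The viscosity version of the Rauch--Taylor theorem proved in \cite{BM} therefore has no analogue in $W^{2,Q}_\mX$.
\end{example}

\begin{remark}\label{limits}
The constant $\delta_0$ comes from a compactness argument and we have not estimated it. The number $4/5$ is a convenient value for which \eqref{cond} holds.

In $\He^1$ the exponent $Q+1$ is the limit of what small perturbations can give. Indeed $\|\partial_z\phi\|_{L^2}\le\|\tr\DD\phi\|_{L^2}$ for all $\phi\in C_c^\infty(\He^1)$, see \cite{DM}, so the quadratic term in \eqref{second} is nonnegative for $p\ge5/2$. Our results say nothing about the validity of \eqref{ABP} for $q>Q+4/5$, or of \eqref{Alex} for $q\ge Q+1$. We have also not treated other Carnot groups.
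\end{remark}

\begin{thebibliography}{DGN2}

\bibitem[AGT]{AGT} F. Abedin, C. E. Guti\'errez, G. Tralli, Harnack's inequality for a class of non-divergent equations in the Heisenberg group, Comm. Partial Differential Equations 42 (2017), 1644--1658.

\bibitem[AFS]{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 1--50.

\bibitem[BCK]{BCK} Z. M. Balogh, A. Calogero, A. Krist\'aly, Sharp comparison and maximum principles via horizontal normal mapping in the Heisenberg group, J. Funct. Anal. 269 (2015), 2669--2708.

\bibitem[BM]{BM} M. Bardi, P. Mannucci, Comparison principles and Dirichlet problem for equations of Monge--Amp\`ere type associated to vector fields, arXiv preprint, December 2009.

\bibitem[Bh]{Bh} R. Bhatia, Matrix Analysis, Springer, New York, 1997.

\bibitem[Da]{Da} B. Dacorogna, Direct Methods in the Calculus of Variations, 2nd ed., Springer, New York, 2008.

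\bibitem[DGN1]{DGN1} D. Danielli, N. Garofalo, D.-M. Nhieu, On the best possible character of the $L^Q$ norm in some a priori estimates for non-divergence form equations in Carnot groups, Proc. Amer. Math. Soc. 131 (2003), 3487--3498.

\bibitem[DGN2]{DGN2} D. Danielli, N. Garofalo, D.-M. Nhieu, Notions of convexity in Carnot groups, Comm. Anal. Geom. 11 (2003), 263--341.

\bibitem[DM]{DM} A. Domokos, J. J. Manfredi, Subelliptic Cordes estimates, Proc. Amer. Math. Soc. 133 (2005), 1047--1056.

\bibitem[Fo]{Fo} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, Ark. Mat. 13 (1975), 161--207.

\bibitem[GaT]{GaT} N. Garofalo, F. Tournier, New properties of convex functions in the Heisenberg group, Trans. Amer. Math. Soc. 358 (2006), 2011--2055.

\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, Berlin, 1983.

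\bibitem[GM]{GM} C. E. Guti\'errez, A. Montanari, Maximum and comparison principles for convex functions on the Heisenberg group, Comm. Partial Differential Equations 29 (2004), 1305--1334.

\bibitem[GuT]{GuT} C. E. Guti\'errez, F. Tournier, Harnack inequality for a degenerate elliptic equation, Comm. Partial Differential Equations 36 (2011), 2103--2116.

\bibitem[LM]{LM} Z. Liu, J. Mal\'y, A strictly convex Sobolev function with null Hessian minors, Calc. Var. Partial Differential Equations 55 (2016), Art. 58.

\bibitem[MS]{MS} S. M\"uller, V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, Ann. of Math. 157 (2003), 715--742.

\bibitem[RT]{RT} J. Rauch, B. A. Taylor, The Dirichlet problem for the multidimensional Monge--Amp\`ere equation, Rocky Mountain J. Math. 7 (1977), 345--364.

\end{thebibliography}

\end{document}
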